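# The join of aperiodic semigroups and groups is decidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that one can decide whether a finite semigroup divides the direct product of a finite aperiodic semigroup and a finite group. Equivalently, one can decide whether a regular language is a Boolean combination of star-free languages and group languages. Separation, covering and pointlike sets are decidable as well. The proof adapts the prefix-code induction of Place and Zeitoun to compute one star-free partition that is optimal for all finite groups at once. The same induction shows that this join is κ-tame, and that the pseudovariety of aperiodic semigroups is completely κ-tame.

## 1. Introduction

Let $\mathbf A$ and $\mathbf G$ be the pseudovarieties of finite aperiodic semigroups and of finite groups. Their join $\mathbf A\vee\mathbf G$ consists of the divisors of products $S\times H$ with $S\in\mathbf A$ and $H\in\mathbf G$. Whether its membership problem is decidable is a long-standing question, usually attributed to Schützenberger and Rhodes. In general, a join of decidable pseudovarieties can be undecidable [1].

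### Previous results

The best earlier results that I know of are the following.

- Membership in $\mathbf A\vee\mathbf G$ was characterized for restricted inputs. McAlister treated orthodox and regular semigroups [15]. Extensions beyond the regular case are due to Steinberg and to Fountain, Gomes and Gould; see [12].
- Decidability was known when $\mathbf A$ is replaced by certain smaller classes, such as the $\mathcal J$-trivial [4, 18] or the $\mathcal R$-trivial semigroups [5].
- Pointlike sets are decidable for $\mathbf A$ (Henckell [13]) and for $\mathbf G$ (Ash [10]). Place and Zeitoun [17] proved that covering is decidable for the star-free closure of the group languages. That class is larger than the join, and their result does not decide the join.
- For equations modulo $\mathbf A$, reducibility was known for pointlike and idempotent pointlike systems [6]. Decidability was also known for stable pairs and triples [14]. Rhodes announced that $\mathbf A$ is κ-tame (see [8]), but I know of no published proof. The 2025 survey [3] lists $\mathbf A$ as tame for pointlike systems.

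### New results

Call regular languages $L_1,\dots,L_k\subseteq\Sigma^*$ **$\mathbf V$-inseparable** if $\bigcap_i\eta(L_i)\neq\emptyset$ for every morphism $\eta$ from $\Sigma^*$ into a monoid in $\mathbf V$. For $k=2$, deciding this is the separation problem. For arbitrary $k$, it is equivalent to covering and to computing pointlike sets [2].

**Theorem 1.** *Membership, separation and covering are decidable for $\mathbf A\vee\mathbf G$. More generally, let $\mathbf H$ be a pseudovariety of groups. If $\mathbf H$ has decidable separation, then $\mathbf A\vee\mathbf H$ has decidable separation and membership. If $\mathbf H$ has decidable covering, then so does $\mathbf A\vee\mathbf H$.*

Besides $\mathbf G$, this applies to abelian groups [11], $p$-groups [19] and nilpotent groups [9], all of which have decidable pointlike sets. It follows from a uniformity theorem, in which the partition depends on neither $\psi$ nor $\eta$.

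**Theorem 2.** *Given a morphism $\varphi:\Sigma^*\to M$ into a finite monoid, one can compute a finite partition $\mathcal K$ of $\Sigma^*$ into star-free languages with the following property. Let $K\in\mathcal K$, let $\psi$ be a morphism from $\Sigma^*$ into a finite group, and let $\eta$ be a morphism from $\Sigma^*$ into a finite aperiodic monoid $S$. Then there is $s\in S$ such that, for every $u\in K$, some word $u'$ satisfies*
$$\varphi(u')=\varphi(u),\qquad \psi(u')=\psi(u),\qquad \eta(u')=s.$$

The third result concerns equations, in the framework of Almeida and Steinberg [8].

A *κ-term* is built from letters of $\Sigma$ and variables, using products and the operation $x\mapsto x^{\omega-1}$. A *system* is a finite set of equations between κ-terms. *Constraints* consist of a morphism from $\Sigma^+$ into a finite semigroup and a prescribed value in that semigroup for each variable.

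A *solution modulo $\mathbf V$* assigns to each variable an element of the free profinite semigroup on $\Sigma$ with the prescribed value, so that $\mathbf V$ satisfies the resulting equations. We call $\mathbf V$ *κ-reducible* for a system if, under any constraints, the existence of a solution implies the existence of one given by variable-free κ-terms.

Suppose that $\mathbf V$ is recursively enumerable and that equality of κ-terms over $\mathbf V$ is decidable. Then $\mathbf V$ is *completely κ-tame* if it is κ-reducible for all systems. It is *κ-tame* if it is κ-reducible for graph systems, which have one equation $xy=z$ for each edge $x\xrightarrow{y}z$ of a finite directed graph.

**Theorem 3.** *If a pseudovariety of groups $\mathbf H$ is κ-reducible for a system, then so is $\mathbf A\vee\mathbf H$. Consequently:*

1. *$\mathbf A$ is completely κ-tame.*
2. *$\mathbf A\vee\mathbf G$ is κ-tame.*
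3. *$\mathbf A\vee\mathbf{Ab}$ is completely κ-tame, where $\mathbf{Ab}$ is the class of finite abelian groups.*

In particular, solvability modulo $\mathbf A$ of an arbitrary constrained system is decidable. As in [8], one searches in parallel for a solution in κ-terms and for a finite obstruction. I do not claim an elementary complexity bound for any of these algorithms.

### Method

Place and Zeitoun [17], developing an argument of Wilke [20], build star-free partitions by cutting words along prefix codes of bounded synchronization delay. Their induction is on the size of a finite semiring of "ratings".

We run this induction on subsets of $M$, but prove its conclusion for all their lifts to subsets of $M\times H$, where $H$ is any group. The group does not enter the induction parameter, so it does not affect the partition. This requires a new base case, which rests on the fact that a power of a loop is trivial in a finite group.

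Sections 2 and 3 prove Theorems 1 and 2 using only finite monoids. Section 4 proves Theorem 3.

## 2. Ratings and cuts

Alphabets are finite and nonempty, and $1$ denotes the empty word. We use two classical facts:

- A language is star-free if and only if a finite aperiodic monoid recognizes it (Schützenberger).
- If $f$ is an idempotent in the minimal ideal of a finite semigroup $T$, then $fTf$ is a group.

For a monoid $N$, let $\mathcal P(N)$ be the monoid of its nonempty subsets. We extend any map $\rho:\Sigma\to\mathcal P(N)$ to words multiplicatively, and to languages by $\rho(L)=\bigcup_{w\in L}\rho(w)$.

A **rating** is a map $\rho:\Sigma\to\mathcal P(M)$ with $M$ a finite monoid. Throughout, $n=|M|$. Put
$$R_+=\{\rho(L):\emptyset\ne L\subseteq\Sigma^+\},\qquad R_*=\{\rho(L):\emptyset\ne L\subseteq\Sigma^*\}.$$
These finite families are computable. Call $\rho$ **basic** if the semigroup $\{\rho(w):w\in\Sigma^+\}$ has exactly one idempotent. We then denote that idempotent by $E$; it is a subset of $M$. Every rating on a one-letter alphabet is basic.

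**Lemma 4.** *If $\rho$ is not basic, then some letter $c$ satisfies $R_*\rho(c)\subsetneq R_+$ or $\rho(c)R_*\subsetneq R_+$.*

*Proof.* Both families are always contained in $R_+$. Suppose that both equal $R_+$ for every $c$. Since $R_+R_*=R_+$, induction on the length of $w\in\Sigma^+$ gives
$$R_*\rho(w)=(R_+)^{|w|}=\rho(w)R_*.$$
Let $\rho(u)$ and $\rho(v)$ be idempotent, with $u,v\in\Sigma^+$. Replacing $u$ and $v$ by powers, we may assume $|u|=|v|$. Then $\rho(u)\in R_*\rho(v)$ and $\rho(v)\in\rho(u)R_*$. Hence $\rho(u)=\rho(u)\rho(v)=\rho(v)$, so $\rho$ is basic. ∎

Our inductive statements are invariant under reversing words and products. We may therefore always assume the first alternative in Lemma 4.

### Cutting at a letter

Let $|\Sigma|\ge2$, let $c\in\Sigma$, and put $B=\Sigma\setminus\{c\}$. Then $P=B^*c$ is a prefix code with synchronization delay $1$.

Let $D$ be a finite partition of $B^*$ into nonempty star-free languages, and write $[u]$ for the block containing $u$. Regard $D$ as an alphabet, and define
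$$\lambda:P^*\to D^*,\qquad \lambda(u_1c\cdots u_kc)=[u_1]\cdots[u_k].$$
A word $w$ containing $c$ factors uniquely as $\ell(w)\,c\,w'\,r(w)$, with $\ell(w),r(w)\in B^*$ and $w'\in P^*$. Put $\mu(w)=\lambda(w')$. We call $(\ell(w),\mu(w),r(w))$ the **coordinates** of $w$. The words with coordinates in $U\times W\times V$ form the language
$$\langle U,W,V\rangle=U\,c\,\lambda^{-1}(W)\,V.$$
The **derived rating** $\rho':D\to\mathcal P(M)$ is given by $\rho'(d)=\rho(d)\rho(c)$.

**Lemma 5.** *If $U,V\subseteq B^*$ and $W\subseteq D^*$ are star-free, then so is $\langle U,W,V\rangle$, effectively. Moreover, the family $R_+$ of $\rho'$ is contained in the family $R_*\rho(c)$ of $\rho$.*

*Proof.* Since $B^*$ is star-free over $\Sigma$, every star-free language over $B$ is star-free over $\Sigma$. The language $P^*=\{1\}\cup\Sigma^*c$ is also star-free. The map $\lambda^{-1}$ sends $\{1\}$ to $\{1\}$ and $\{d\}$ to $dc$. It commutes with union, with concatenation, and with complement relative to $P^*$. This proves the first claim.

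If $\emptyset\ne W\subseteq D^+$, then $\lambda^{-1}(W)=Lc$ for some nonempty language $L$. Thus $\rho'(W)=\rho(L)\rho(c)$. ∎

### Lifts and loops

A **lift** of $\rho$ is a map $\tau:\Sigma\to\mathcal P(M\times H)$, where $H$ is a group, such that each $\tau(a)$ projects onto $\rho(a)$. Then $\tau(L)$ projects onto $\rho(L)$ for every language $L$.

**Lemma 6.** *Let $\alpha_k=(m_k,h_k)\in M\times H$ for $1\le k\le n$. There are $0\le i<j\le n$ such that the idempotent $e=(m_{i+1}\cdots m_j)^\omega$ satisfies*
$$\alpha_1\cdots\alpha_i\,(e,1)=\alpha_1\cdots\alpha_i,\qquad \alpha_1\cdots\alpha_j\,(e,1)=\alpha_1\cdots\alpha_j.$$
*If $\rho$ is basic and each $m_k$ lies in $\rho(a_k)$ for some letter $a_k$, then $e\in E$.*

*Proof.* Two of the $n+1$ products $m_1\cdots m_k$, $0\le k\le n$, coincide. Let $i<j$ be their indices. For the last claim, choose $t\ge1$ such that both $(m_{i+1}\cdots m_j)^t$ and $\rho(a_{i+1}\cdots a_j)^t$ are idempotent. These are $e$ and $E$, and the first belongs to the second. ∎

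## 3. Decidability of the join

Let $N$ be a finite monoid. Call a submonoid $\mathcal F$ of $\mathcal P(N)$ **saturated** if:

- it contains all nonempty subsets of its members;
- it contains $\bigcup\mathcal G$ for every subsemigroup $\mathcal G\subseteq\mathcal F$ that is a group.

Closure conditions of this kind originate in Henckell's work [13].

**Proposition 7.** *Given a rating $\rho$, one can compute a finite star-free partition $\mathcal K$ of $\Sigma^*$ with the following property. Let $\tau$ be a lift of $\rho$ with finite group $H$, and let $\mathcal F\subseteq\mathcal P(M\times H)$ be a saturated family containing every $\tau(a)$, $a\in\Sigma$. Then $\tau(K)\in\mathcal F$ for all $K\in\mathcal K$.*

*Proof.* We use lexicographic induction on $(|R_+|,|\Sigma|)$.

**Case 1: $\rho$ is basic.** Let $\mathcal K$ consist of the singletons $\{w\}$ with $|w|<2n$ and the languages $x\Sigma^*y$ with $|x|=|y|=n$. Fix $\tau$ and $\mathcal F$. The claim holds for the singletons because $\mathcal F$ is a submonoid.

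Let $T=\{\tau(w):w\in\Sigma^+\}\subseteq\mathcal F$. Choose $z\in\Sigma^+$ such that $\tau(z)$ is an idempotent in the minimal ideal of $T$. The set $\tau(z\Sigma^*z)$ is the union of the group $\tau(z)T\tau(z)$, so it belongs to $\mathcal F$.

We claim that every word $x$ of length $n$ satisfies
$$\tau(x)\subseteq\tau(xz\Sigma^*).\tag{1}$$
Let $\alpha\in\tau(x)$. Lemma 6 gives factorizations $x=x'x''$ and $\alpha=\alpha'\alpha''$, and an idempotent $e\in E$, such that
$$\alpha'\in\tau(x'),\qquad \alpha''\in\tau(x''),\qquad \alpha'(e,1)=\alpha'.$$
Since $\rho$ is basic, $\rho(x''z)^k=E$ for some $k\ge1$. So $(e,h)\in\tau((x''z)^k)$ for some $h\in H$. Hence $(e,1)=(e,h)^{|H|}$ lies in $\tau(x''z\Sigma^*)$, and
$$\alpha=\alpha'(e,1)\alpha''\in\tau(x'x''z\Sigma^*).$$
This proves (1).

Symmetrically, $\tau(y)\subseteq\tau(\Sigma^*zy)$ whenever $|y|=n$. Therefore
$$\tau(x\Sigma^*y)\subseteq\tau(x)\,\tau(z\Sigma^*z)\,\tau(y).$$
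The right side belongs to $\mathcal F$, so the left side does too.

**Case 2: $\rho$ is not basic.** By Lemma 4 and symmetry, choose $c$ with $R_*\rho(c)\subsetneq R_+$.

Apply induction to the restriction of $\rho$ to $B=\Sigma\setminus\{c\}$. This gives a partition $D$ of $B^*$. By Lemma 5, the derived rating $\rho'$ has a smaller first parameter, so induction gives a partition $\mathcal W$ of $D^*$. Set
$$\mathcal K=D\ \cup\ \{\langle U,W,V\rangle:U,V\in D,\ W\in\mathcal W\}.$$
By Lemma 5, this is a computable star-free partition of $\Sigma^*$.

Now fix $\tau$ and $\mathcal F$. The choice of $D$ gives $\tau(d)\in\mathcal F$ for every $d\in D$. Thus $\tau'(d)=\tau(d)\tau(c)$ defines a lift of $\rho'$ with values in $\mathcal F$. The choice of $\mathcal W$ then gives $\tau'(W)\in\mathcal F$ for every $W\in\mathcal W$. Finally,
$$\tau(\langle U,W,V\rangle)=\tau(U)\,\tau(c)\,\tau'(W)\,\tau(V)\in\mathcal F.\qquad∎$$

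**Proof of Theorem 2.** Apply Proposition 7 to $\rho(a)=\{\varphi(a)\}$. Given $\psi:\Sigma^*\to H$ and $\eta:\Sigma^*\to S$, take the lift $\tau(a)=\{(\varphi(a),\psi(a))\}$ and put
$$\mathcal F=\{X\ne\emptyset: X\subseteq\tau(\eta^{-1}(s))\text{ for some }s\in S\}.$$
The conclusion of Theorem 2 says exactly that $\tau(K)\in\mathcal F$. Clearly $\mathcal F$ is a submonoid, contains each $\tau(a)$, and is closed under nonempty subsets. It remains to check the condition on groups.

Let $\mathcal G\subseteq\mathcal F$ be a group. The finite semigroup
$$T=\{(X,s)\in\mathcal G\times S:X\subseteq\tau(\eta^{-1}(s))\}$$
projects onto $\mathcal G$. Let $f$ be an idempotent in its minimal ideal. The group $fTf$ still projects onto $\mathcal G$. Its projection to $S$ is a single element $s$, because $S$ is aperiodic. Hence $\bigcup\mathcal G\subseteq\tau(\eta^{-1}(s))$, and $\mathcal F$ is saturated. ∎

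**Proof of Theorem 1.** Let $\varphi$ recognize $L_1,\dots,L_k$, and compute $\mathcal K$ by Theorem 2. We prove the following equivalence.

> The languages $L_1,\dots,L_k$ are $(\mathbf A\vee\mathbf H)$-inseparable if and only if, for some $K\in\mathcal K$, the languages $L_1\cap K,\dots,L_k\cap K$ are $\mathbf H$-inseparable.

Since $\Sigma^*$ is free, every morphism into a member of $\mathbf A\vee\mathbf H$ factors through a pair $(\eta,\psi)$, where $\eta$ maps into a member of $\mathbf A$ and $\psi$ into a member of $\mathbf H$. It suffices to consider such pairs.

Suppose that the right-hand condition holds for $K$, and let $(\eta,\psi)$ be given. There are words $u_i\in L_i\cap K$ with a common $\psi$-image. Theorem 2 replaces them by words $u_i'\in L_i$ with a common $(\eta,\psi)$-image.

Conversely, suppose that each $K$ has a morphism $\psi_K$ into a member of $\mathbf H$ with $\bigcap_i\psi_K(L_i\cap K)=\emptyset$. Let $\psi$ be the product of the $\psi_K$. Let $\eta$ be a morphism into a finite aperiodic monoid that recognizes every block. Words $u_i\in L_i$ with a common $(\eta,\psi)$-image would lie in one block $K$ and have a common $\psi_K$-image, which is impossible. This proves the equivalence.

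The claims about separation and covering follow. For $\mathbf H=\mathbf G$, the right-hand condition is decidable by Ash's theorem that $\mathbf G$-pointlike sets are computable [10].

For membership, take $\varphi$ onto a given monoid $M$. Then $M$ belongs to a pseudovariety $\mathbf V$ if and only if no two distinct fibres of $\varphi$ are $\mathbf V$-inseparable. Finally, a semigroup belongs to $\mathbf A\vee\mathbf H$ if and only if it does so after a new identity is adjoined. To see this, adjoin a new identity to the aperiodic factor as well. ∎

## 4. Equations

### 4.1. The free pro-aperiodic monoid

Let $F=F(\Sigma)$ be the free pro-aperiodic monoid on $\Sigma$. We use the following standard facts.

- $F$ is compact, and $\Sigma^*$ is a dense set of isolated points. The other elements, called *infinite*, form an ideal.
- The clopen subsets of $F$ are the closures of the star-free languages.
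- Every map from $\Sigma$ into a pro-aperiodic monoid extends to a continuous morphism on $F$.
- Every $w\in F$ satisfies $w^{\omega-1}=w^\omega=w^{\omega+1}$.
- An infinite element has a unique prefix and a unique suffix of each finite length. If the words $x$ and $y$ are a prefix and a suffix of it, then it lies in the clopen set $xFy$.

An *ω-word* is an element of $F$ obtained from $1$ and the letters by products and ω-powers.

Fix a cut $(c,D)$ as in Section 2. Identify $F(B)$ with the closure of $B^*$, and each block of $D$ with its closure. By Lemma 5, inverse images of star-free languages under $\ell,\mu,r$ are star-free. These maps therefore extend continuously to the clopen ideal $F\setminus F(B)$, with values in $F(B)$, $F(D)$ and $F(B)$ respectively. Only $\mu$ depends on $D$.

Let $u$ and $v$ have coordinates $(\ell,\mu,r)$ and $(\ell',\mu',r')$, and let $b\in F(B)$. By continuity, the following elements have the coordinates shown:
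$$\begin{aligned}
bu&:\ (b\ell,\ \mu,\ r),&\qquad uv&:\ (\ell,\ \mu[r\ell']\mu',\ r'),\\
ub&:\ (\ell,\ \mu,\ rb),& u^\omega&:\ (\ell,\ (\mu[r\ell])^\omega\mu,\ r).
\end{aligned}\tag{2}$$

### 4.2. Values of κ-terms

From now on, the group $H$ in a lift may be infinite. On $M\times H$, define $(m,h)^{\omega-1}=(m^{\omega-1},h^{-1})$. Write $x^{\omega-2}$ for $(x^{\omega-1})^2$. The following identities hold in profinite monoids and in groups:
$$x^{\omega-1}=x\,x^{\omega-2}=x^{\omega-2}x=(x^n)^{\omega-1}x^{n-1},\qquad (xy)^{\omega-1}=x(yx)^{\omega-2}y.\tag{3}$$

For a lift $\tau$, call the pairs $(a,\alpha)$ with $a\in\Sigma$ and $\alpha\in\tau(a)$ *generators*. Let $T_\tau$ be the smallest submonoid of $F\times(M\times H)$ that contains the generators and is closed under the $(\omega-1)$-power. Put
$$\hat\tau(w)=\{\alpha:(w,\alpha)\in T_\tau\},\qquad \hat\tau(K)=\bigcup_{w\in K}\hat\tau(w).$$
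This is an analogue for κ-terms of a set-valued map used in [14]. We have $\hat\tau(u)\hat\tau(v)\subseteq\hat\tau(uv)$, and $\tau(w)\subseteq\hat\tau(w)$ for finite $w$. If $\alpha\in\hat\tau(u)$, then $\alpha^{\omega-1}\in\hat\tau(u^\omega)$.

**Lemma 8.** *Let $\tau$ be a lift of $\rho$.*

*(a) If $K\subseteq F$ is clopen, the projection of $\hat\tau(K)$ to $M$ is $\rho(K\cap\Sigma^*)$.*

*(b) For words $x,y$, we have $\hat\tau(xFy)\subseteq\tau(x)\,\hat\tau(F)\,\tau(y)$.*

*(c) If $\rho$ is basic, $e\in E$ is idempotent, and $s\ne1$ is an ω-word, then $(e,1)\in\hat\tau(s)\,\hat\tau(s^\omega)$.*

*Proof.* (a) The closure of $\{(w,m):w\in\Sigma^*,\ m\in\rho(w)\}$ in $F\times M$ is a closed submonoid. It is therefore closed under the $(\omega-1)$-power, and contains the projection of $T_\tau$. Since $K\times\{m\}$ is open, every $m$ in the projection of $\hat\tau(K)$ belongs to $\rho(K\cap\Sigma^*)$. The converse is clear.

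(b) By (3) and induction on its construction, every nonidentity element of $T_\tau$ is a generator times an element of $T_\tau$. The same holds with the generator on the right. Remove $|x|$ generators on the left and $|y|$ on the right. By uniqueness of prefixes and suffixes, their letters spell $x$ and $y$.

(c) We first show that some word $u\in\Sigma^+$ has $\rho(u)$ contained in the projection of $\hat\tau(s)$. This is clear when $s$ is a letter, and it is preserved by products.

Suppose that $u$ works for $s$. Then $u^n$ works for $s^\omega$, by the following insertion argument, which also appears in [6]. An element of $\rho(u^n)$ is the projection of a product $\alpha_1\cdots\alpha_n$ with all $\alpha_k\in\hat\tau(s)$. With $i,j$ as in Lemma 6, put $\beta=\alpha_{i+1}\cdots\alpha_j$. Inserting $\beta\beta^{\omega-1}\in\hat\tau(s^\omega)$ after the first $i$ factors does not change the product. So the product lies in $\hat\tau(s^\omega)$.

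Now take $u$ for the given $s$, and $k\ge1$ with $\rho(u)^k=E$. Some pair $(e,h)$ belongs to $\hat\tau(s)^k$. Hence
$$(e,1)=(e,h)(e,h)^{\omega-1}\in\hat\tau(s)\,\hat\tau(s^{k-1}s^\omega)=\hat\tau(s)\,\hat\tau(s^\omega).\qquad∎$$

The next lemma replaces Case 1 of Proposition 7. There the word $z$ depended on the lift, whereas the element $f$ below does not.

**Lemma 9.** *Let $\rho$ be basic. Let $f\ne1$ be an ω-word such that $fzf=f$ for every word $z$ of length less than $2n$. Let $x,y$ be words of length $n$, and let $p,q$ be ω-words. Then every lift $\tau$ satisfies*
$$\hat\tau(xFy)\subseteq\hat\tau(xpfqy).$$

*Proof.* Let $\alpha\in\tau(x)$. By Lemma 6, write $x=x'x''$ and $\alpha=\alpha'(e,1)\alpha''$, with $\alpha'\in\tau(x')$, $\alpha''\in\tau(x'')$ and $e\in E$ idempotent. Lemma 8(c), applied to $s=x''pf$, gives $\alpha\in\hat\tau(xpf)\hat\tau(F)$. The symmetric statement holds for $y$. With Lemma 8(b), we obtain
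$$\hat\tau(xFy)\subseteq\hat\tau(xpf)\,\hat\tau(F)\,\hat\tau(fqy).\tag{4}$$

Put $J=\tau(\Sigma^{<n})$ and $Y=J\,\hat\tau(f)\,J$. We claim that $\hat\tau(F)\subseteq J\cup Y$.

Since $f$ is idempotent, Lemma 8(c) gives $(e,1)\in\hat\tau(f)$ for every idempotent $e\in E$. Insert $(e,1)$ at both positions given by Lemma 6. The hypothesis on $f$ then shows that $\tau(\Sigma^n)\subseteq Y$.

The same hypothesis gives $YY\subseteq Y$ and $\hat\tau(f)Y\subseteq\hat\tau(f)J$. As $J\tau(\Sigma)\subseteq J\cup Y$, we get $Y\tau(\Sigma)\subseteq Y$. Symmetrically, $\tau(\Sigma)Y\subseteq Y$. So $\tau(\Sigma^{\ge n})\subseteq Y$, and $J\cup Y$ is a submonoid containing $\tau(\Sigma)$.

Next we check closure under the $(\omega-1)$-power. Let $\alpha\in\tau(u)$, $\gamma\in\hat\tau(f)$ and $\beta\in\tau(v)$, with $|u|,|v|<n$. By (3),
$$(\alpha\gamma\beta)^{\omega-1}=\alpha\cdot\big((\gamma\beta\alpha)^{\omega-2}\gamma\big)\cdot\beta.$$
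The middle factor lies in $\hat\tau((fvu)^\omega f)=\hat\tau(f)$, so $Y$ is closed under this power. If $\alpha\in\tau(w)$ for a nonempty word $w$, then $\alpha^n\in Y$, and so $\alpha^{\omega-1}=(\alpha^n)^{\omega-1}\alpha^{n-1}\in Y$. This proves the claim.

Substitute the claim into (4). Since $fuf=fufvf=f$ for $|u|,|v|<n$, the lemma follows. ∎

### 4.3. Preserving finitely many relations

**Proposition 10.** *Let $\rho$ be a rating and $W\subseteq F$ a finite set. Let $Z\subseteq W\setminus\{1\}$ satisfy $z^\omega\in W$ for all $z\in Z$. There are a map $\theta:W\to F$ and clopen sets $K_w\ni w$, for $w\in W$, such that:*

*(i) $\theta(w)=w$ if $w$ is a letter or $1$;*

*(ii) $\theta(uv)=\theta(u)\theta(v)$ whenever $u,v,uv\in W$;*

*(iii) $\theta(z^\omega)=\theta(z)^\omega$ for all $z\in Z$;*

*(iv) $\hat\tau(K_w)\subseteq\hat\tau(\theta(w))$ for every $w\in W$ and every lift $\tau$ of $\rho$.*

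*Proof.* Let $\nu$ be the least length of a finite word in $Z$, with $\nu=\infty$ if there is none. We use lexicographic induction on
$$(|Z|,\ |R_+|,\ \nu,\ |\Sigma|).$$
The size of $W$ is not a parameter.

**Base case: $\rho$ is basic, and either $\nu=\infty$ or $|\Sigma|=1$.**

The finite prefixes of an infinite element $w\in W$ define a right-infinite word $\xi_w$. Group these finitely many words into classes, placing two in the same class when they have a common tail. In each class, choose a common tail $\zeta$ far enough out that every member can be written $\xi_w=u_w\zeta$ with $|u_w|\ge n$. Define an ω-word $p_w$ as follows.

- If $\zeta$ is not ultimately periodic, then $u_w$ is unique. Put $p_w=u_w$.
- Otherwise, we may take $\zeta=vvv\cdots$ with $v$ primitive. Put $p_w=u_wv^\omega$. This does not depend on the choice of $u_w$, since two choices differ by a final power of $v$.

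Thus $p_w$ depends only on $\xi_w$ and begins with the first $n$ letters of $w$. Also, $p_{uw}=u\,p_w$ whenever $u$ is finite and $w,uw\in W$. Define ω-words $q_w$ symmetrically, using suffixes.

List as $s_1,\dots,s_k$ all words of length less than $2n$ and all products $q_up_v$ with $u,v\in W$ infinite. Put
$$f_0=1,\qquad f_i=(f_{i-1}s_if_{i-1})^\omega.$$
Then $f_if_{i-1}=f_{i-1}f_i=f_i$. It follows by induction that $f_is_jf_i=f_i$ for all $j\le i$. Hence $f=f_k$ satisfies $fs_jf=f$ for every $j$. It is an idempotent ω-word different from $1$.

For finite $w$, put $\theta(w)=w$ and $K_w=\{w\}$. For infinite $w$, with prefix $x$ and suffix $y$ of length $n$, put
$$\theta(w)=p_w\,f\,q_w,\qquad K_w=xFy.$$

Property (i) is clear, and (iv) follows from Lemma 9. If one factor in (ii) is finite, (ii) follows from the construction of $p_w$ and $q_w$. If both are infinite, it follows from $p_{uv}=p_u$, $q_{uv}=q_v$ and $fq_up_vf=f$.

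For infinite $z$, we have $\theta(z^\omega)=\theta(z)$, and this element is idempotent. This gives (iii) when $\nu=\infty$. If $\Sigma=\{a\}$, the only infinite element is $a^\omega$. Then $\theta$ is the identity, and (iii) holds again.

**Inductive step.** In all remaining cases $|\Sigma|\ge2$. Choose a letter $c$ as follows.

- If $\rho$ is not basic, use Lemma 4 and symmetry to choose $c$ with $R_*\rho(c)\subsetneq R_+$.
- If $\rho$ is basic, take $z_0\in Z$ of length $\nu$ and choose $c$ with $z_0\notin c^*$.

Put $B=\Sigma\setminus\{c\}$, $W^c=W\setminus F(B)$ and $Z^c=Z\setminus F(B)$.

*The blocks.* Let $W_0$ consist of $W\cap F(B)$ and the elements $\ell(u)$, $r(u)$ and $r(u)\ell(v)$, for $u,v\in W^c$. Let $Z_0=Z\cap F(B)$.

Induction applies to $(\rho|_B,W_0,Z_0)$. Indeed, either $|Z_0|<|Z|$, or the first three parameters do not increase and the alphabet shrinks. We obtain a map $\theta_0$ and neighbourhoods of the points of $W_0$. For the same reason, induction applies to $(\rho|_B,\{b\},\emptyset)$ for every $b\in F(B)$.

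Shrink the neighbourhoods of the points of $W_0$ so that they are disjoint. By compactness, cover the rest of $F(B)$ by finitely many neighbourhoods from the singleton instances, and remove overlaps. This gives a finite partition $D$ of $F(B)$ into nonempty clopen sets, and elements $t_d\in F(B)$, such that
$$\hat\tau(d)\subseteq\hat\tau(t_d)\ \text{ for all }d\in D\text{ and all lifts }\tau,\qquad t_{[w]}=\theta_0(w)\ \text{ for }w\in W_0.\tag{5}$$
Here $\hat\tau$ has the same values on $F(B)$ whether it is computed over $B$ or over $\Sigma$. This is because any use of a generator $(c,\alpha)$ puts the first coordinate outside $F(B)$.

*Words over the blocks.* For $z\in Z^c$, put $z'=\mu(z)[r(z)\ell(z)]$, and let $Z_1$ be the set of these elements. Let $W_1\subseteq F(D)$ consist of their ω-powers and of the elements
$$\mu(u),\qquad [r(u)\ell(v)],\qquad \mu(u)[r(u)\ell(v)]\qquad(u,v\in W^c).$$

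We check that induction applies to $(\rho',W_1,Z_1)$. We have $|Z_1|\le|Z|$, and the second parameter does not increase, by Lemma 5. Moreover:

- If $\rho$ is not basic, the second parameter decreases.
- If $\rho$ is basic and $z_0\in B^*$, then $|Z_1|<|Z|$.
- If $\rho$ is basic and $z_0$ contains $c$, then the length of $z_0'$ is the number of occurrences of $c$ in $z_0$. This is less than $\nu$.

We obtain a map $\theta_1$ and neighbourhoods $K^1_v$, for $v\in W_1$.

*The construction.* Let $\sigma:F(D)\to F$ be the continuous morphism with $\sigma(d)=t_dc$. For $w\in W\cap F(B)$, put $\theta(w)=\theta_0(w)$ and $K_w=[w]$. For $w\in W^c$ with coordinates $(\ell,\mu,r)$, put
$$\theta(w)=\theta_0(\ell)\;c\;\sigma(\theta_1(\mu))\;\theta_0(r),$$
and let $K_w$ be the clopen set of elements with coordinates in $[\ell]\times K^1_\mu\times[r]$.

*Proof of (i)–(iii).* For elements of $F(B)$, these properties are inherited from $\theta_0$. The letter $c$ has coordinates $(1,1,1)$, so (i) holds. If exactly one factor in (ii) lies in $F(B)$, use (2) and property (ii) of $\theta_0$.

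Let $u,v,uv\in W^c$, and put $d=[r(u)\ell(v)]$. By (2), (5) and the properties of $\theta_0$ and $\theta_1$,
$$\theta_1(\mu(uv))=\theta_1(\mu(u))\,d\,\theta_1(\mu(v)),\qquad \sigma(d)=\theta_0(r(u))\,\theta_0(\ell(v))\,c.$$
These equalities give (ii).

Let $z\in Z^c$ have coordinates $(\ell,\mu,r)$. Put $g=\theta_0(\ell)c$ and $h=\sigma(\theta_1(\mu))\theta_0(r)$. Then $\theta(z)=gh$ and $\sigma(\theta_1(z'))=hg$. By (2), $\mu(z^\omega)=(z')^\omega\mu$. Therefore
$$\theta(z^\omega)=g(hg)^\omega h=(gh)^\omega,$$
which proves (iii).

*Proof of (iv).* For $w\in F(B)$, this is (5). For the other elements, fix a lift $\tau$ and put $\tau'(d)=\hat\tau(d)\tau(c)$. By Lemma 8(a), $\tau'$ is a lift of $\rho'$. We need two inclusions:
$$\hat\tau(v)\subseteq\hat\tau(\ell(v))\,\tau(c)\,\widehat{\tau'}(\mu(v))\,\hat\tau(r(v))\qquad\text{for }v\in F\setminus F(B),\tag{6}$$
$$\widehat{\tau'}(v)\subseteq\hat\tau(\sigma(v))\qquad\text{for }v\in F(D).\tag{7}$$

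We prove (6) by induction on the construction of a pair $(v,\alpha)\in T_\tau$. It is clear for generators. For products, use (2) and the inclusion
$$\hat\tau(r)\,\hat\tau(\ell')\,\tau(c)\subseteq\tau'([r\ell']).$$
For powers, let $\alpha=\alpha_\ell\gamma\alpha_\mu\alpha_r$ be a factorization as in (6). By (3),
$$\alpha^{\omega-1}=\alpha_\ell\,\gamma\cdot\big((\alpha_\mu\alpha_r\alpha_\ell\gamma)^{\omega-2}\alpha_\mu\big)\cdot\alpha_r.$$
By (2), the middle factor belongs to $\widehat{\tau'}(\mu(v^\omega))$. This proves (6).

For (7), consider the map $(v,\alpha)\mapsto(\sigma(v),\alpha)$. It preserves products and $(\omega-1)$-powers. By (5), it sends the generators of $T_{\tau'}$ into $T_\tau$, and (7) follows.

Finally, let $w\in W^c$ have coordinates $(\ell,\mu,r)$. Combining (5), (6), (7) and property (iv) of $\theta_1$ gives
$$\hat\tau(K_w)\subseteq\hat\tau(\theta_0(\ell))\,\tau(c)\,\hat\tau\big(\sigma(\theta_1(\mu))\big)\,\hat\tau(\theta_0(r))\subseteq\hat\tau(\theta(w)).\qquad∎$$

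### 4.4. Proof of Theorem 3

Let $\delta$ be a solution modulo $\mathbf A\vee\mathbf H$. Adjoin a new identity to the constraint semigroup, obtaining $\varphi:\Sigma^*\to M$, and put $\rho(a)=\{\varphi(a)\}$. For each variable $x$, let $w_x\in F$ be the image of $\delta(x)$.

Let $W$ consist of the $w_x$ and the values in $F$ of all subterms of the system. Let $Z$ consist of the values, other than $1$, of those subterms to which an $(\omega-1)$-power is applied. Apply Proposition 10. By (i)–(iii) and induction on subterms, the assignment $x\mapsto\theta(w_x)$ satisfies the equations in $F$.

Now strengthen the constraints by requiring that the image of each variable $x$ in $F$ lie in $K_{w_x}$. These sets are clopen, so this can be enforced by pairing $\varphi$ with another morphism into a finite monoid and prescribing the values taken by $\delta$. Then $\delta$ is a solution modulo $\mathbf H$ under the stronger constraints. By hypothesis, there is such a solution $\delta'$ given by κ-terms.

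Let $H$ be the free group on $\Sigma$, and take the lift $\tau(a)=\{(\varphi(a),a)\}$. Apart from the identity, $T_\tau$ consists of the triples of values of variable-free κ-terms in $F$, $M$ and $H$. By (iv), for each $x$ there is a κ-term $\delta''(x)$ such that:

- its value in $F$ is $\theta(w_x)$;
- its values in $M$ and in the free group are those of $\delta'(x)$.

So $\delta''$ satisfies the original constraints and solves the system modulo $\mathbf A$. It agrees with $\delta'$ in every finite group, so it also solves the system modulo $\mathbf H$. It is therefore a solution modulo $\mathbf A\vee\mathbf H$. This proves the first assertion.

For the three consequences, we use the following results.

1. The trivial pseudovariety is κ-reducible for every system, since any words with the prescribed values form a solution.
2. $\mathbf G$ is κ-reducible for graph systems, by Ash's theorem ([10]; [8, Theorem 4.9]).
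3. $\mathbf{Ab}$ is κ-reducible for every system [7].

Equality of κ-terms is decidable over $\mathbf A$ by McCammond's theorem [16]. Over $\mathbf G$ and $\mathbf{Ab}$, it is equality in the free group and in the free abelian group respectively. An equality holds over a join exactly when it holds over both factors. Finally, all three pseudovarieties in the theorem are recursively enumerable. ∎
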